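\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{{\bf The rigidity of Poisson actions\\ and of their reduced spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Canonical Lie group actions on Poisson manifolds can be reduced whether or not they have a momentum map. We show that, for compact connected groups and closed manifolds, the reduced spaces cannot be changed by perturbing the action: any two sufficiently close canonical actions are conjugate by a Poisson isotopy. Nothing is assumed about the Poisson structure or about momentum maps, and the statement is false for finite groups. The underlying fact is that two close actions of a compact connected group are conjugate inside the closure of the group of diffeomorphisms that they generate, so rigidity holds for all geometric structures at once. The same method turns approximate actions of compact semisimple groups into true ones. It yields a smooth Levi--Malcev theorem, with compact Levi factor, for arbitrary tensor fields and singular foliations.
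\end{abstract}

\section{Introduction}

Let a Lie group $G$ act properly and canonically on a Poisson manifold $M$. The Hamiltonian vector fields $X_f$ of the invariant functions span an integrable distribution $A_G'$, and the projection ${\cal J}:M\to M/A_G'$ onto its leaf space is the {\bfi optimal momentum map} of Ortega and Ratiu~\cite{optimal}. Ortega~\cite{ortega} proved that if the isotropy group $G_\rho$ of a value $\rho$ acts properly on ${\cal J}^{-1}(\rho)$, then $M_\rho={\cal J}^{-1}(\rho)/G_\rho$ is symplectic. Its form $\omega_\rho$ takes the value $\{f,h\}$ on the projections of $X_f$ and $X_h$. This frees Marsden--Weinstein reduction~\cite{mw} from the existence of a momentum map. It is then natural to ask whether the rigidity theory of compact group actions can be freed from it too, and in particular whether the spaces $M_\rho$ are stable under perturbation of the action.

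Close actions of a compact group on a closed manifold are conjugate by a diffeomorphism~\cite{palais, gk}. On a symplectic manifold, Moser's path method makes this diffeomorphism canonical. On a Poisson manifold, Ginzburg~\cite{ginzburg} showed that smooth families of canonical actions are trivial. This does not settle the case of two close actions, for one has no path joining them; the group of Poisson diffeomorphisms need not even be locally path connected~\cite{marcut}. Miranda, Monnier, and Zung~\cite{mmz} proved rigidity for Hamiltonian actions of compact semisimple groups, and Esposito and Miranda~\cite{em} extended their method to infinitesimal momentum maps. The method is a Nash--Moser iteration in which the Hamiltonians are smoothed at each step. In the absence of a momentum map one would have to smooth Poisson vector fields, and smoothing destroys the Poisson condition. To our knowledge the general question has remained open, even for the circle.

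The local theory meets the same obstacle. Conn's linearization theorem~\cite{conn} and the smooth Levi decomposition of Monnier and Zung~\cite{mz} produce a compact semisimple symmetry near a zero of a Poisson structure, again by smoothing functions. For singular foliations, the general Levi theorems of Cerveau~\cite{cerveau} and of Laurent-Gengoux and Ryvkin~\cite{lr} are formal.

In this note we remove the obstacle by not smoothing at all. We prove that canonical actions of compact connected groups on closed Poisson manifolds are always rigid, and that connectedness is necessary. The conjugating map is a limit of words in the two actions, so it preserves whatever both of them preserve (Theorem~\ref{rigidity}). We also prove an existence theorem for semisimple groups (Theorem~\ref{existence}) and deduce a smooth Levi--Malcev theorem (Theorem~\ref{levi}).

The main idea is that the Haar integral of a {\it connected} group can be approximated by finite sums with coefficients $\pm1$. Such a sum makes sense in any group of diffeomorphisms, as a product, and products lose no derivatives. The other ingredients are classical: averaging as in~\cite{palais, gk}, the Whitehead lemmas, and the interpolation estimates of Nash--Moser theory~\cite{hamilton}. Fisher and Margulis~\cite{fm} also combine repeated finite averages with interpolation, for groups with property~(T).

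\section{Symmetry sheaves, products, and averages}

Throughout, $M$ is a closed manifold, $G$ is a compact connected Lie group of dimension $D$, and $\Phi$ is a smooth action of $G$ on $M$ with infinitesimal generators $\xi_M$, $\xi\in\fg$. Actions are compared as maps $G\times M\to M$. We often write $g$ for $\Phi_g$ and $e^\xi$ for $\exp\xi$. We fix an invariant inner product on $\fg$, an orthonormal basis $\xi_1,\dots,\xi_D$, and a closed ball $B\subset\fg$ centered at $0$ with $\exp(B)=G$. The constants $C$, $C_r$, and those implied by $O(\cdot)$ depend only on $\Phi$, on our fixed choices, and on $r$.

\begin{definition}
A {\bfi symmetry sheaf} on a manifold is a sheaf $\fa$ of real vector spaces of smooth vector fields such that:
\begin{description}
\item[(i)] each $\fa(U)$ is closed under $C^\infty$ convergence on compact subsets of $U$;
\item[(ii)] the local flows of sections of $\fa$ carry sections of $\fa$ to sections of $\fa$.
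\end{description}
\end{definition}

The Poisson vector fields form a symmetry sheaf. So do the fields that preserve any given tensor fields or subbundles, and the fields tangent to the leaves of any Stefan--Sussmann foliation, such as $A_G'$. Intersections of symmetry sheaves are symmetry sheaves.

A smooth family $f_p$, $p\in P$, of diffeomorphisms of $M$ is {\bfi adapted} to $\fa$ over an open set $U$ if each $f_p$ maps $\fa|_U$ onto $\fa|_{f_p(U)}$ and each parameter derivative $(\partial f_p)\circ f_p^{-1}$ is a section of $\fa$ over $f_p(U)$. By the chain rule, compositions, inverses, and reparametrizations of adapted families are adapted, over the sets where the domains match.

For example, let $\sigma$ be a linear map from $\fg$ to the vector fields on $M$, and let $a(\xi)$ be the time--one map of $\sigma(\xi)$. Then $a(\xi)$, $\xi\in B$, is adapted over $U$ provided that the trajectories issuing from $U$ stay, up to time one, in an open set over which the fields $\sigma(\xi)$ are sections of $\fa$. Indeed, $(\partial_\eta a)\circ a^{-1}=\int_0^1a(t\xi)_*\sigma(\eta)\,dt$. The same holds for an action of $G$ generated by sections of $\fa$.

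We embed $M$ equivariantly in an orthogonal representation $E$ of $G$~\cite{mostow}. The group acts on $V=C^\infty(M,E)$ by $(g\cdot v)(x)=g\,v(g^{-1}x)$, preserving the supremum norm $\|\cdot\|_0$. We write $\xi\cdot v$ for the derived action. Let $P$ be a point, $[0,1]$, $B$, or $G$. For a smooth family $f:P\times M\to M$ we put
\[
\hat f=f-\id,\qquad |f|_r=\|\hat f\|_{C^r(P\times M)}.
\]
Derivatives with respect to the parameter are thus included in $|f|_r$. Note that $\widehat{gfg^{-1}}=g\cdot\hat f$, and recall the interpolation inequality
\begin{equation}
\label{interpolation}
|f|_j\le C_r\,|f|_0^{1-j/r}\,|f|_r^{j/r},\qquad 0\le j\le r.
\end{equation}

\begin{proposition}
\label{products}
There is $\delta>0$ with the following property. Let $f_1,\dots,f_L$ be families with $\sum|f_j|_1\le\delta$, and let $F=f_1^{\epsilon_1}\circ\dots\circ f_L^{\epsilon_L}$, with $\epsilon_j=\pm1$. Then, with constants independent of $L$,
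\[
|F|_r\le C_r\sum_j|f_j|_r\quad(r\ge1),\qquad
\Big\|\hat F-\sum_j\epsilon_j\hat f_j\Big\|_0\le C\Big(\sum_j|f_j|_1\Big)^2 .
\]
\end{proposition}

\noindent\textbf{Proof.\ \ } Embed $P$ in some $\R^q$. There is a linear operator, bounded in every $C^r$ norm, that extends maps $P\times M\to E$ to compactly supported maps $\R^q\times E\to E$ (use tubular neighborhoods and~\cite{seeley}). It extends each $f_j$ to a diffeomorphism $(p,x)\mapsto(p,x+\hat f_j(p,x))$, and products and inverses of the extensions restrict to those of the families. We may therefore work in a Euclidean space, with $\|v\|_r$ the largest supremum of a partial derivative of $v$ of order at most $r$.

For $|\alpha|\ge1$, the derivative $\partial^\alpha(v\circ f)$ equals $(\partial^\alpha v)\circ f$ plus a sum of terms $\big((\partial^\beta v)\circ f\big)\prod_i\partial^{\gamma_i}\hat f$. In each of them the product is nonempty, $|\beta|,|\gamma_i|\ge1$, and $(|\beta|-1)+\sum(|\gamma_i|-1)=|\alpha|-1$. Interpolating every factor between the orders $1$ and $|\alpha|$ gives, for $|f|_1\le1$,
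\[
\|v\circ f\|_r\le\|v\|_r+C_r\big(\|v\|_r|f|_1+\|v\|_1|f|_r\big).
\]
The standard estimate $|f^{-1}|_r\le C_r|f|_r$, valid for small $|f|_1$ (see~\cite{conn, hamilton}), reduces the first assertion to the case $\epsilon_j=1$. Put $F_j=f_j\circ\dots\circ f_L$. Since $\hat F_j=\hat F_{j+1}+\hat f_j\circ F_{j+1}$, we have
\[
|F_j|_r\le\big(1+C_r|f_j|_1\big)|F_{j+1}|_r+\big(1+C_r|F_{j+1}|_1\big)|f_j|_r
\]
as long as $|F_{j+1}|_1\le1$. For $r=1$ and small $\delta$, induction shows that this condition always holds. The first assertion follows because $\prod_j(1+C_r|f_j|_1)\le e^{C_r\delta}$.

For the second, note that $\widehat{f^{-1}}=-\hat f\circ f^{-1}$. Hence $\hat F$ is the sum of the maps $\epsilon_j\hat f_j$, each composed with a map at distance at most $\sum_i|f_i|_0$ from the identity. \quad $\blacksquare$

\medskip

For each integer $n\ge1$ we choose a Borel partition of $G$ into at most $Cn^D$ cells $G_i$ of diameter at most $1/n$, and elements $\theta_i\in B$ with $e^{\theta_i}\in G_i$. The next statement is the one that fails for disconnected groups.

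\begin{proposition}
\label{integer}
For each $n$ there are $L\le Cn^{D+1}$ elements $\eta_j\in B$ and signs $\epsilon_j=\pm1$ such that every $C^2$ function $u$ on $G$, with values in a Banach space, satisfies
\[
\sum_{j=1}^L\epsilon_j\,u(e^{\eta_j})=\int_Gu(h)\,dh+O\big(n^{-1}\|u\|_{C^2}\big).
\]
\end{proposition}

\noindent\textbf{Proof.\ \ } Let $m_i$ be the Haar measure of $G_i$, so that $\sum m_i=1$, and put $u_i(t)=u(e^{t\theta_i})$. Up to an error of the stated size, the integral is $u(e)+\sum_im_i\big(u_i(1)-u_i(0)\big)$. By Taylor's formula,
\[
m_i\big(u_i(1)-u_i(0)\big)=\sum_{k=0}^{n-1}\Big[u_i\Big(\frac{k+m_i}{n}\Big)-u_i\Big(\frac kn\Big)\Big]+O\big(m_in^{-1}\|u\|_{C^2}\big).
\]
Summing over $i$ gives the result. \quad $\blacksquare$

\medskip

We also need an integral form of Whitehead's lemma.

\begin{proposition}
\label{whitehead}
Suppose that $G$ is semisimple. There are finite signed measures $\nu_j$ and $\mu^\xi_{jl}$ on $G$, the latter depending linearly on $\xi\in\fg$, with the following property. Given a linear map $c:\fg\to V$, put
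\[
R(\eta,\zeta)=\eta\cdot c(\zeta)-\zeta\cdot c(\eta)-c([\eta,\zeta]),\qquad
y=\sum_j\int_Gh\cdot c(\xi_j)\,d\nu_j(h).
\]
Then
\begin{equation}
\label{homotopy}
c(\xi)=\xi\cdot y+\sum_{j,l}\int_Gh\cdot R(\xi_j,\xi_l)\,d\mu^\xi_{jl}(h).
\end{equation}
\end{proposition}

\noindent\textbf{Proof.\ \ } Let $T$ be the Green operator of the bi-invariant metric on $G$ followed by $\mathbf d^*$. As $H^1(G;\R)=0$, every one--form satisfies $\alpha=\mathbf dT\alpha+T\mathbf d\alpha$. The operator $T$ has an integrable kernel. Hence, identifying $\fg$ with the left invariant vector fields, there are finite measures such that
\[
(T\alpha)(e)=\sum_j\int\alpha(\xi_j)\,d\nu_j,\qquad
(T\omega)_e(\xi)=\sum_{j,l}\int\omega(\xi_j,\xi_l)\,d\mu^\xi_{jl}
\]
for all one--forms $\alpha$ and two--forms $\omega$. Apply this to the $V$--valued form $\alpha_h(\xi)=h\cdot c(\xi)$, whose differential is $(\mathbf d\alpha)_h(\eta,\zeta)=h\cdot R(\eta,\zeta)$. Since $T$ commutes with left translations, $(T\alpha)(h)=h\cdot y$. Evaluating $\alpha=\mathbf dT\alpha+T\mathbf d\alpha$ at $e$ gives~(\ref{homotopy}). \quad $\blacksquare$

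\section{The rigidity theorem}

We first state the results and their consequences; the three theorems are proved at the end of the section. We set $K=2D+4$ and $\ell=12(K+1)(2K+3)$.

\begin{theorem}[Rigidity]
\label{rigidity}
Let $\Phi$ be a smooth action of a compact connected Lie group $G$ on a closed manifold $M$. For every smooth action $\Phi'$ in a certain $C^\ell$--neighborhood of $\Phi$ there is a smooth isotopy $\Psi_t$, $t\in[0,1]$, with $\Psi_0=\id$, such that:
\begin{description}
\item[(i)] $\Phi'_g=\Psi_1\circ\Phi_g\circ\Psi_1^{-1}$ for all $g\in G$.
\item[(ii)] Each $\Psi_t$ is a $C^\infty$ limit of elements of the group generated by the maps $\Phi_g$ and $\Phi'_g$.
\item[(iii)] The time--dependent vector field that generates $\Psi_t$ is a section of every symmetry sheaf that contains the generators of both actions.
\item[(iv)] The isotopy tends to the identity in $C^\infty$ as $\Phi'$ tends to $\Phi$ in $C^\infty$.
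\end{description}
\end{theorem}

\begin{corollary}[Rigidity of Poisson actions]
\label{poisson}
Let $M$ be a closed Poisson manifold and let $G$ be compact and connected.
\begin{description}
\item[(i)] Every canonical action $\Phi'$ sufficiently $C^\ell$--close to a canonical action $\Phi$ is conjugate to it by a Poisson isotopy.
\item[(ii)] The conjugacy identifies the optimal momentum maps of $\Phi$ and $\Phi'$, and their symplectic reduced spaces. If one of the actions has a standard momentum map, so does the other.
\item[(iii)] Up to Poisson diffeomorphisms, $M$ carries only countably many canonical $G$--actions.
\end{description}
\end{corollary}

\noindent\textbf{Proof.\ \ } Poisson diffeomorphisms form a closed group, which gives {\bf (i)}. The map $\Psi_1$ is equivariant and preserves the brackets of invariant functions. It therefore matches the distributions $A_G'$, their leaves, the groups $G_\rho$, and the forms $\omega_\rho$. It also transports momentum maps, so {\bf (ii)} holds. Finally, the conjugacy classes are disjoint open subsets of a separable space. \quad $\blacksquare$

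\begin{remark}
\normalfont
The neighborhood in Theorem~\ref{rigidity} depends only on $\Phi$, and not on the structure to be preserved. The theorem applies equally to Jacobi, Dirac, CR, and generalized complex structures, and to foliations, however singular these may be. For semisimple $G$ equivariant momentum maps are unique, so Corollary~\ref{poisson} contains the Poisson equivalence of close smooth momentum maps on closed manifolds proved in~\cite{mmz}. \quad $\blacklozenge$
\end{remark}

\begin{example}
\normalfont
{\bf Connectedness is necessary.} Let $M=(\R/2\pi\mathbb Z)^4$, with coordinates $(x,\theta,p,q)$. For $k\ge1$ choose smooth functions $\chi_k\ge0$ and $\tilde\chi_k$ of $x$, supported in $(2^{-k},2^{1-k})$, with $\chi_k\not\equiv0$ and with $\tilde\chi_k=1$ on the support of $\chi_k$. Take even integers $N_k$ so large that $\tilde\chi_k/N_k\to0$ in $C^\infty$. Then take $c_k>0$ so small that
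\[
f=2+\sum_kc_k\,\chi_k(x)\cos N_k\theta
\]
is smooth and positive. The leaves of the Poisson tensor $f\,\partial_p\wedge\partial_q$ are tori of area $4\pi^2/f$, so every Poisson diffeomorphism preserves $f$. The involutions
\[
\tau(x,\theta,p,q)=(x,-\theta,p,q),\qquad
\tau_k(x,\theta,p,q)=\big(x,\,2\pi\tilde\chi_k(x)/N_k-\theta,\,p,\,q\big)
\]
are canonical, and $\tau_k\to\tau$ in $C^\infty$. On the fixed set $\theta\in\{0,\pi\}$ of $\tau$ we have $f\ge2$. On the other hand, $\tau_k$ fixes the points with $\chi_k(x)>0$ and $\theta=\pi/N_k$, where $f<2$. Hence no Poisson diffeomorphism conjugates $\tau_k$ to $\tau$. \quad $\blacklozenge$
\end{example}

The second theorem produces actions out of vector fields that satisfy the commutation relations only approximately.

\begin{theorem}[Existence]
\label{existence}
Let $\Phi$ be a smooth action of a compact connected semisimple group $G$ on a closed manifold $M$. For every linear map $\sigma$ from $\fg$ to the smooth vector fields that lies in a certain $C^\ell$--neighborhood of $\xi\mapsto\xi_M$, there is a diffeomorphism $\Psi$ of $M$ with the following property. Every symmetry sheaf that contains $\sigma(\fg)$ contains the generators of the action $\Psi\circ\Phi_g\circ\Psi^{-1}$. Moreover, $\Psi\to\id$ in $C^\infty$ as $\sigma(\xi)\to\xi_M$ in $C^\infty$.
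\end{theorem}

\begin{corollary}[Persistence of symmetry]
Suppose that a compact connected semisimple group acts on a closed Poisson manifold $(M,\Pi)$ with a momentum map $\mathbf J$. Then every Poisson tensor $\Pi'$ sufficiently $C^\ell$--close to $\Pi$ is isomorphic to an invariant Poisson tensor whose symplectic leaves contain the orbits.
\end{corollary}

\noindent\textbf{Proof.\ \ } Let $\sigma(\xi)$ be the $\Pi'$--Hamiltonian field of $\langle\mathbf J,\xi\rangle$. Apply Theorem~\ref{existence} to the sheaf of fields that preserve $\Pi'$ and are tangent to its leaves, and take $\Psi^*\Pi'$. \quad $\blacksquare$

\medskip

Near a fixed point no closeness hypothesis is needed.

\begin{theorem}[Smooth Levi--Malcev theorem]
\label{levi}
Let $\fa$ be a symmetry sheaf on a manifold $N$ and let $m\in N$.
\begin{description}
\item[(i)] Let $\fk\subset\mathfrak{gl}(T_mN)$ be a compact semisimple Lie algebra whose elements are linear parts of germs of $\fa$ vanishing at $m$. Then there is a chart with values in $T_mN$, centered at $m$ and with differential the identity, in which the linear vector fields of $\fk$ are sections of $\fa$.
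\item[(ii)] Suppose that two local actions of a compact connected group fix $m$, have the same linear part, and are generated by sections of $\fa$. Then they are conjugate near $m$ by the time--one map of a time--dependent section of $\fa$ whose value and linear part at $m$ vanish.
\end{description}
\end{theorem}

\begin{corollary}[Normal forms]
\label{normal}
\ 
\begin{description}
\item[(i)] Let a compact connected group act with a fixed point $m$. If two invariant germs at $m$ of Poisson structures, or of any tensor fields, are isomorphic by a diffeomorphism tangent to the identity, then they are equivariantly isomorphic.
\item[(ii)] Let ${\cal F}$ be an involutive, locally finitely generated sheaf of modules of vector fields, all vanishing at $m$. Assume that ${\cal F}$ is closed in the $C^\infty$ topology, as it is when it has analytic generators~\cite{malgrange}. Let $I_m$ be the ideal of germs of functions vanishing at $m$. If taking linear parts maps ${\cal F}_m/I_m{\cal F}_m$ isomorphically onto a compact semisimple Lie algebra $\fk$, then in a suitable smooth chart ${\cal F}$ is generated by the linear fields of $\fk$.
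\end{description}
\end{corollary}

\noindent\textbf{Proof.\ \ } {\bf (i)} Let $\varphi_*\Pi_0=\Pi_1$. The actions $\Phi$ and $\varphi\Phi\varphi^{-1}$ preserve $\Pi_1$ and have the same linear part. Hence $\varphi\Phi\varphi^{-1}=\Psi\Phi\Psi^{-1}$ for some $\Psi$ preserving $\Pi_1$, and $\Psi^{-1}\varphi$ is the required isomorphism.

\noindent{\bf (ii)} The sheaf ${\cal F}$ is invariant under its own flows~\cite{as}, so it is a symmetry sheaf. The linear fields given by Theorem~\ref{levi} span ${\cal F}_m/I_m{\cal F}_m$. By Nakayama's lemma they generate ${\cal F}_m$, and hence they generate ${\cal F}$ near $m$. \quad $\blacksquare$

\begin{remark}
\normalfont
Part (ii) of the corollary is an analog of Conn's theorem for singular foliations. We do not know whether it holds for modules that are not closed. Part (i) derives equivariant normal forms from ordinary ones; compare the equivariant splitting theorems in~\cite{miranda zung, frejlich}, which also allow disconnected groups. Unlike~\cite{conn, mz}, Theorem~\ref{levi} does not assert that the action it produces on a Poisson manifold has a momentum map. The value of $\ell$ is not meant to be optimal. Semisimplicity is needed in Theorem~\ref{existence}, as is shown by the constant multiples of an irrational linear field on $\mathbb T^2$ close to a periodic one. \quad $\blacklozenge$
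\end{remark}

\medskip

\noindent\textbf{Proof of Theorems~\ref{rigidity} and~\ref{existence}.\ \ } In both cases the distance to $\Phi$ is measured by a family $b$ close to the identity. In the first case we put
\[
b(g)=\Phi'_g\circ\Phi_g^{-1},\qquad g\in G.
\]
In the second we consider a family $a(\xi)$, $\xi\in B$, with $a(0)=\id$, and put
\[
b(\xi)=a(\xi)\circ e^{-\xi}.
\]
Initially $a(\xi)$ is the time--one map of $\sigma(\xi)$. Under either hypothesis $|b|_\ell$ is as small as we wish. We write $v=\hat b$.

Fix a large integer $n$. By a {\bfi conjugate} of $b$ we mean a family
\[
p\longmapsto g(p)\circ b(\eta(p))\circ g(p)^{-1},
\]
where the maps $g$ and $\eta$ have derivatives of each order bounded independently of $n$. Its norm $|\cdot|_r$ is at most $C_r|b|_r$. The {\bfi first order term} of a product of conjugates, raised to powers $\epsilon_j=\pm1$, is $\sum_j\epsilon_j\,g_j\cdot v(\eta_j)$.

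In Steps 1 and 2 we construct, in each of the two cases, a change of variables $\psi$ and a new family $b'$. Both will be products of at most $Cn^{D+2}$ conjugates of $b^{\pm1}$, and the first order term of $b'$ will be $O(n^{-1}|b|_3+|b|_1^2)$ in the supremum norm. By Proposition~\ref{products} there is then a constant $\delta_0>0$ such that, whenever $n^K|b|_1\le\delta_0$,
\begin{align}
|\psi|_r+|b'|_r&\le C_r\,n^K|b|_r\qquad(r\ge1),\label{high}\\
|b'|_0&\le C\big(n^{-1}|b|_3+n^K|b|_1^2\big).\label{low}
\end{align}
The essential point is that~(\ref{high}) loses no derivatives and that the exponent $K$ does not depend on $r$.

\medskip

\noindent{\bf Step 1: improving an action.} Since $\Phi$ and $\Phi'$ are actions, $b(gh)=b(g)\circ g\,b(h)\,g^{-1}$. Hence $v(gh)=v(g)+g\cdot v(h)+O(|b|_1^2)$. Integrating in $h$, we find that $y=\int_Gv(h)\,dh$ satisfies
\begin{equation}
\label{coboundary}
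v(g)-y+g\cdot y=O(|b|_1^2).
\end{equation}
With the elements and signs of Proposition~\ref{integer}, define the isotopy
\[
\psi(t)=\prod_{j=1}^Lb(e^{t\eta_j})^{\epsilon_j},\qquad t\in[0,1].
\]
It starts at the identity and consists of words in $\Phi$ and $\Phi'$. The first order term of $\psi(1)$ is $y+O(n^{-1}|b|_2)$. We replace $\Phi'$ by the action $\psi(1)^{-1}\circ\Phi'\circ\psi(1)$, which corresponds to
\[
b'(g)=\psi(1)^{-1}\circ b(g)\circ g\,\psi(1)\,g^{-1}.
\]
By~(\ref{coboundary}), the first order term of $b'$ is $O(n^{-1}|b|_2+|b|_1^2)$, as required.

\medskip

\noindent{\bf Step 2: improving an approximate action.} Consider a word $w=a(\eta_1)^{\epsilon_1}\cdots a(\eta_L)^{\epsilon_L}$, and let $g_w=e^{\epsilon_1\eta_1}\cdots e^{\epsilon_L\eta_L}\in G$. Substituting $a(\eta)=b(\eta)e^\eta$ and moving the elements of $G$ to the right, we obtain
\[
w\circ g_w^{-1}=\prod_jg_j\,b(\eta_j)^{\epsilon_j}g_j^{-1}.
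\]
Here $g_j$ is the product of the first $j-1$ factors of $g_w$ if $\epsilon_j=1$, and of the first $j$ factors if $\epsilon_j=-1$. Let $\Lambda(w)=\sum\epsilon_j\,g_j\cdot v(\eta_j)$. Then
\[
\Lambda(ww')=\Lambda(w)+g_w\cdot\Lambda(w').
\]

As $v(0)=0$, we have $v(\eta)=c(\eta)+O(|\eta|^2|b|_2)$, where $c:\fg\to V$ is the derivative of $v$ at $0$. Let $R$ and $y$ be associated to $c$ as in Proposition~\ref{whitehead}. Observe that
\[
\|R(\xi_j,\xi_l)\|_{C^1}+\|y\|_{C^2}\le C|b|_3 .
\]

For $\eta,\zeta\in B$ put $\zeta'=\mathrm{Ad}_{e^\eta}\zeta\in B$ and
\[
Q(\eta,\zeta)=a(\eta)\,a(\zeta)\,a(\eta)^{-1}a(\zeta')^{-1}.
\]
Then $g_Q=e$ and
\[
\Lambda(Q(\eta,\zeta))=v(\eta)+e^\eta\cdot v(\zeta)-e^{\zeta'}\cdot v(\eta)-v(\zeta').
\]
This expression vanishes when $\eta=0$ or $\zeta=0$. Its mixed second derivative at the origin is $R(\eta,\zeta)$, and its third derivatives are $O(|b|_3)$. Consequently,
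\begin{equation}
\label{commutator}
\Lambda(Q(\eta,\zeta))=R(\eta,\zeta)+O\big(|\eta|\,|\zeta|\,(|\eta|+|\zeta|)\,|b|_3\big).
\end{equation}
Moreover, $\Lambda\big(a(\theta)Qa(\theta)^{-1}\big)=e^\theta\cdot\Lambda(Q)$.

For $\xi\in B$ let $m_{ijl}(\xi)=\mu^\xi_{jl}(G_i)$. These numbers are linear in $\xi$, and $\sum|m_{ijl}(\xi)|\le C$. Define
\[
Z(\xi)=\prod_{i,j,l}\Big[a(\theta_i)\,Q\Big(-\frac{m_{ijl}(\xi)\,\xi_j}{n},\frac{\xi_l}{n}\Big)\,a(\theta_i)^{-1}\Big]^n,
\qquad
W(\xi)=\big[Z(\xi)\,a(\xi/n)\big]^n .
\]
For large $n$ all the arguments lie in $B$. We have $g_Z=e$, $g_W=e^\xi$, and $W(0)=\id$. The word $W$ has at most $Cn^{D+2}$ letters. Each partial product of $g_W$ is $e^{k\xi/n}$, with $0\le k\le n$, times a product of at most six exponentials whose arguments have bounded derivatives in $\xi$. Hence $W(\xi)e^{-\xi}$ is a product of conjugates of $b^{\pm1}$ in the above sense.

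By~(\ref{commutator}), and because the cells have diameter at most $1/n$,
\begin{align*}
\Lambda(Z(\xi))&=-\frac1n\sum_{i,j,l}m_{ijl}(\xi)\,e^{\theta_i}\cdot R(\xi_j,\xi_l)+O(n^{-2}|b|_3)\\
&=-\frac1n\sum_{j,l}\int_Gh\cdot R(\xi_j,\xi_l)\,d\mu^\xi_{jl}(h)+O(n^{-2}|b|_3).
\end{align*}
Formula~(\ref{homotopy}) now gives $\Lambda\big(Z(\xi)a(\xi/n)\big)=n^{-1}\xi\cdot y+O(n^{-2}|b|_3)$. Therefore
\[
\Lambda(W(\xi))=\frac1n\sum_{k=0}^{n-1}e^{k\xi/n}\cdot(\xi\cdot y)+O(n^{-1}|b|_3)=e^\xi\cdot y-y+O(n^{-1}|b|_3).
\]
Finally, the diffeomorphism
\[
\psi=\prod_{i,j}\Big[e^{\theta_i}\,b\Big(-\frac{\nu_j(G_i)\,\xi_j}{n}\Big)\,e^{-\theta_i}\Big]^n
\]
has first order term $-y+O(n^{-1}|b|_2)$. We put $a'(\xi)=\psi^{-1}W(\xi)\psi$. Then $a'(0)=\id$ and
\[
b'(\xi)=\psi^{-1}\circ W(\xi)e^{-\xi}\circ e^\xi\psi e^{-\xi}.
\]
The first order term of $b'$ is $y+(e^\xi\cdot y-y)-e^\xi\cdot y+O(n^{-1}|b|_3)=O(n^{-1}|b|_3)$, as required.

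\medskip

\noindent{\bf Step 3: convergence.} Let $s=1/(2K+3)$. Fix a large number $t_0$ and set
\[
t_{k+1}=t_k^{1+s},\qquad n_k=\lceil t_k^{2s}\rceil .
\]
Starting from $b_0=b$ with $|b_0|_\ell\le t_0^{-1}$, apply Step 1 or Step 2 to $b_k$ with $n=n_k$, and call the results $\psi_k$ and $b_{k+1}$. We claim that this is always possible and that
\begin{equation}
\label{induction}
|b_k|_0\le t_k^{-1},\qquad |b_k|_\ell\le t_k^{2K+1}.
\end{equation}
Assume~(\ref{induction}) for some $k$. As $3(2K+2)/\ell=s/2$, inequality~(\ref{interpolation}) gives $|b_k|_3\le Ct_k^{-1+s/2}$. Thus $n_k^K|b_k|_1\le Ct_k^{-5s/2}\le\delta_0$, and the step can be performed. By~(\ref{low}) and~(\ref{high}),
\[
|b_{k+1}|_0\le C\big(t_k^{-1-3s/2}+t_k^{-1-2s}\big),\qquad
|b_{k+1}|_\ell\le Ct_k^{-s}\,t_{k+1}^{2K+1}.
\]
If $t_0$ is large enough, this proves~(\ref{induction}) for $k+1$.

For any $r\ge1$, inequality~(\ref{high}) gives
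\[
|b_{k+1}|_r\le C_r\,t_k^{-s}\,(t_{k+1}/t_k)^{2K+1}|b_k|_r .
\]
The factors $C_rt_k^{-s}$ are eventually smaller than one, so $|b_k|_r\le C_rt_k^{2K+1}|b_0|_r$ with a new constant. Use this bound at the order $r\ell$ and interpolate with $|b_k|_0\le t_k^{-1}$. We obtain $|b_k|_r\le C_rt_k^{-1+s/2}|b_0|_{r\ell}^{1/\ell}$, and therefore
\begin{equation}
\label{sum}
\sum_k|\psi_k|_r\le C_r\sum_kn_k^K|b_k|_r\le C_r\,|b_0|_{r\ell}^{1/\ell}.
\end{equation}

By~(\ref{sum}) and Proposition~\ref{products}, for small $|b_0|_\ell$ the products $\Psi^{(k)}=\psi_0\circ\dots\circ\psi_{k-1}$ are bounded in every $C^r$ norm and form a Cauchy sequence in $C^0$. They converge in $C^\infty$ to a limit $\Psi$ with $|\Psi|_r\le C_r|b_0|_{r\ell}^{1/\ell}$. This limit is a diffeomorphism in the second case and a smooth isotopy in the first. Also, $b_k\to\id$ in $C^\infty$.

In the first case, the $k$--th action is $\Psi^{(k)}(1)^{-1}\circ\Phi'\circ\Psi^{(k)}(1)$, and it tends to $\Phi$. All the maps $\Psi^{(k)}(t)$ are words in $\Phi$ and $\Phi'$. This proves parts {\bf (i)}, {\bf (ii)}, and {\bf (iv)} of Theorem~\ref{rigidity}. The bound on $|\Psi|_r$ also gives the last assertion of Theorem~\ref{existence}.

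\medskip

\noindent{\bf Step 4: the sheaves.} We prove the remaining assertions in a localized form. Let $U\subset M$ be open and $\Phi$--invariant, and let $U_\lambda$ be the invariant set of points at distance greater than $\lambda$, in $E$, from $M\setminus U$. If $U=M$ then $U_\lambda=M$. Let $\fa$ be a symmetry sheaf on $U$ that contains the restrictions of the generators of both actions in the first case, and of the fields $\sigma(\xi)$ in the second. We claim that the conclusions about $\fa$ hold over $U_\lambda$ with
\begin{equation}
\label{margin}
\lambda=C\,|b_0|_\ell^{1/\ell},
\end{equation}
where $C$ does not depend on $\fa$.

The initial trajectories stay within $|b_0|_0$ of the orbits of $\Phi$. Hence the initial family, $b_0$ in the first case and $a_0$ in the second, is adapted over $U_{|b_0|_0}$. At the $k$--th stage each letter changes the distance to $M\setminus U$ by at most $|b_k|_0$. So if the letters are adapted over $U_{\lambda'}$, a word with $L$ letters is adapted over $U_{\lambda'+L|b_k|_0}$. Each stage thus increases the margin by at most $Cn_k^K|b_k|_1$, and by~(\ref{sum}) the total is at most a number $\lambda$ of the form~(\ref{margin}).

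In the first case $\Phi$ is itself adapted over $U$. By induction, all the families $b_k$ and $\Psi^{(k)}$ are adapted to $\fa$ over $U_\lambda$. After enlarging $C$, the fields that generate the isotopies $\Psi^{(k)}$ are sections of $\fa$ over $U_\lambda$, and so is their limit.

In the second case $W$ is a word in $a_k$, and $a_{k+1}$ is obtained from it by the change of variables $\psi_k$. By induction, $a_k$ is adapted to $(\Psi^{(k)})^*\fa$ over $U_\lambda$. After enlarging $C$, the fields
\[
\Psi^{(k)}_*\Big(\frac{d}{dt}\Big|_{t=0}a_k(t\xi)\Big)
\]
are therefore sections of $\fa$ over $U_\lambda$. They converge to $\Psi_*\xi_M$, which is then a section as well. Taking $U=M$ completes the proof of both theorems. \quad $\blacksquare$

\medskip

\noindent\textbf{Proof of Theorem~\ref{levi}.\ \ } In part {\bf (i)} let $G\subset GL(T_mN)$ be the connected group with Lie algebra $\fk$, which is compact. In part {\bf (ii)} let $G$ be the given group. Use a chart centered at $m$, with differential the identity, to identify a neighborhood of $m$ with a neighborhood of $0$ in $T_mN=\R^d$. Choose the inner product so that the linear action $\Phi$ of $G$ is orthogonal. Then $\Phi$ extends to the sphere $M=\R^d\cup\{\infty\}$. Let $U$ be the open unit ball, and let $\chi$ be a compactly supported function on $\R^d$ equal to one on the ball of radius two. For small $\kappa>0$, let $\fa_\kappa$ be the symmetry sheaf on $U$ obtained by pulling back $\fa$ under $x\mapsto\kappa x$.

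\noindent{\bf (i)} Choose germs $X(\xi)$ of $\fa$, depending linearly on $\xi\in\fk$, that vanish at $0$ and have linear part $\xi$. Put
\[
\sigma_\kappa(\xi)(x)=\xi x+\chi(x)\big(\kappa^{-1}X(\xi)(\kappa x)-\xi x\big).
\]
These fields extend to $M$, are sections of $\fa_\kappa$ over $U$, and tend to $\xi_M$ in $C^\infty$ as $\kappa\to0$. By Step 4, for small $\kappa$ the fields $\Psi_*\xi_M$ are sections of $\fa_\kappa$ near $0$. The maps $b_0(\xi)$ fix $0$ and are tangent to the identity there. This property passes to conjugates, products, and limits, and hence to $\Psi$. Undoing the dilation, $\Psi^{-1}$ provides the required chart.

\noindent{\bf (ii)} By Bochner's linearization theorem we may choose the chart so that the first action is $\Phi$ and the second is $\varphi\Phi\varphi^{-1}$, for a germ $\varphi$ tangent to the identity. The maps
\[
\varphi_\kappa(x)=x+\chi(x)\big(\kappa^{-1}\varphi(\kappa x)-x\big)
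\]
extend to diffeomorphisms of $M$ that tend to the identity in $C^\infty$ as $\kappa\to0$. For small $\kappa$, the action $\Phi'=\varphi_\kappa\Phi\varphi_\kappa^{-1}$ agrees on $U$ with the rescaled second action. By Theorem~\ref{rigidity} and Step 4, it is conjugate to $\Phi$ by an isotopy that is generated near $0$ by sections of $\fa_\kappa$. As in {\bf (i)}, this isotopy fixes $0$ and is tangent to the identity there. Undoing the dilation gives the result. \quad $\blacksquare$

\begin{thebibliography}{99}
\small

\bibitem{as} I. Androulidakis and G. Skandalis. The holonomy groupoid of a singular foliation. {\it J. Reine Angew. Math.} {\bf 626} (2009).

\bibitem{cerveau} D. Cerveau. Distributions involutives singuli\`eres. {\it Ann. Inst. Fourier} {\bf 29} (1979).

\bibitem{conn} J. F. Conn. Normal forms for smooth Poisson structures. {\it Ann. of Math.} {\bf 121} (1985).

\bibitem{em} C. Esposito and E. Miranda. Rigidity of infinitesimal momentum maps. {\it Israel J. Math.} {\bf 219} (2017).

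\bibitem{fm} D. Fisher and G. Margulis. Almost isometric actions, property (T), and local rigidity. {\it Invent. Math.} {\bf 162} (2005).

\bibitem{frejlich} P. Frejlich and I. M\u{a}rcu\c{t}. The normal form theorem around Poisson transversals. {\it Pacific J. Math.} {\bf 287} (2017).

\bibitem{ginzburg} V. L. Ginzburg. Momentum mappings and Poisson cohomology. {\it Internat. J. Math.} {\bf 7} (1996).

\bibitem{gk} K. Grove and H. Karcher. How to conjugate $C^1$--close group actions. {\it Math. Z.} {\bf 132} (1973).

\bibitem{hamilton} R. S. Hamilton. The inverse function theorem of Nash and Moser. {\it Bull. Amer. Math. Soc.} {\bf 7} (1982).

\bibitem{lr} C. Laurent-Gengoux and L. Ryvkin. The neighborhood of a singular leaf. {\it J. \'Ec. polytech. Math.} {\bf 8} (2021).

\bibitem{malgrange} B. Malgrange. {\it Ideals of Differentiable Functions.} Oxford University Press, 1966.

\bibitem{marcut} I. M\u{a}rcu\c{t}. Poisson structures whose Poisson diffeomorphism group is not locally path-connected. Preprint, 2020.

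\bibitem{mw} J. E. Marsden and A. Weinstein. Reduction of symplectic manifolds with symmetry. {\it Rep. Math. Phys.} {\bf 5} (1974).

\bibitem{mmz} E. Miranda, P. Monnier, and N. T. Zung. Rigidity of Hamiltonian actions on Poisson manifolds. {\it Adv. Math.} {\bf 229} (2012).

\bibitem{miranda zung} E. Miranda and N. T. Zung. A note on equivariant normal forms of Poisson structures. {\it Math. Res. Lett.} {\bf 13} (2006).

\bibitem{mz} P. Monnier and N. T. Zung. Levi decomposition for smooth Poisson structures. {\it J. Differential Geom.} {\bf 68} (2004).

\bibitem{mostow} G. D. Mostow. Equivariant embeddings in Euclidean space. {\it Ann. of Math.} {\bf 65} (1957).

\bibitem{ortega} J.-P. Ortega. The symplectic reduced spaces of a Poisson action. arXiv:math/0204154.

\bibitem{optimal} J.-P. Ortega and T. S. Ratiu. The optimal momentum map. arXiv:math/0203040.

\bibitem{palais} R. S. Palais. Equivalence of nearby differentiable actions of a compact group. {\it Bull. Amer. Math. Soc.} {\bf 67} (1961).

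\bibitem{seeley} R. T. Seeley. Extension of $C^\infty$ functions defined in a half space. {\it Proc. Amer. Math. Soc.} {\bf 15} (1964).

\end{thebibliography}

\end{document}
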